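\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{pro}{Problem}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\e{\varepsilon}
\def\D{\nabla}
\def\K{\mathcal K}
\def\X{\langle X\rangle}

\title{Polytopal hole filling for the porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{BAA}, Betel\'u, Aronson and Angenent found numerically that, for $m$ close to $1$, a symmetric hole in a planar solution of $u_t=\Delta u^m$ closes self-similarly in the shape of a rounded regular polygon. We prove this, together with its analogue in every dimension. For any regular polytope $P$ and all $m$ close to $1$, we construct a self-similar focusing solution whose hole tends to $P$ as $m\to1$. It attracts a large class of solutions with the symmetry of $P$. We also show that its anomalous exponent differs from $1$ by an exponentially small quantity, which we compute to leading order.
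\end{abstract}

\maketitle

\section{Introduction}

The focusing problem for the porous medium equation $u_t=\Delta u^m$, $m>1$, asks how a bounded hole in the support of a nonnegative solution is filled. In terms of the pressure $v=\frac m{m-1}u^{m-1}$, the equation reads
\begin{equation}\label{pme}
v_t=\e v\Delta v+|\D v|^2,\qquad x\in\R^d,\ d\ge2,\qquad \e:=m-1 .
\end{equation}
The basic models for a hole closing at $(x,t)=(0,0)$ are the self-similar solutions
\begin{equation}\label{ss}
v(x,t)=(-t)^{2\alpha-1}V\big(x/(-t)^\alpha\big),\qquad t<0 .
\end{equation}
The exponent $\alpha$ is anomalous: scaling does not determine it, and it has to be found together with $V$.

The radial problem is well understood. Aronson and Graveleau \cite{AG} constructed radial solutions of the form \eqref{ss}, and Angenent and Aronson \cite{AA95} proved that they describe radial focusing. In \cite{AA01}, Angenent and Aronson showed that non-radial solutions with $O(d-1)$ symmetry bifurcate from the radial one infinitely often as $m$ decreases to $1$. In the plane, a bifurcation with $k$-fold symmetry occurs at a value $m_k$ for each $k\ge3$ \cite{ABH}. These results give solutions close to the radial one, for $m$ close to a bifurcation value.

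Away from the bifurcation values the evidence has been numerical. Betel\'u, Aronson and Angenent \cite{BAA} started from the pressure
\begin{equation}\label{data}
v_0=\big(r-a_0(1+\eta\cos k\theta)\big)_+,\qquad k\ge3,
\end{equation}
in polar coordinates. For $m<m_k$ they observed convergence to a solution \eqref{ss}. As $m$ decreases, its hole rapidly approaches the regular $k$-gon and its exponent approaches $1$. See also \cite{MJ}. At $m=1$, equation \eqref{pme} becomes the eikonal equation \cite{LSV}, for which essentially every convex final shape is possible \cite{AA03}. So the limit equation does not by itself select a shape, and the following questions remain.

\begin{pro}\label{problem}
Let $P$ be a regular polygon, or more generally a regular polytope.\\
(i) Is there, for $m$ close to $1$, a solution \eqref{ss} whose hole tends to $P$ as $m\to1$?\\
(ii) Does it describe the closing of symmetric holes such as \eqref{data}?\\
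(iii) What is its exponent $\alpha$?
\end{pro}

We answer these questions for a class of polytopes containing the regular ones. Let $\nu_1,\dots,\nu_J$ be distinct unit vectors and put
$$H(y)=\max_j\nu_j\cdot y,\qquad P=\{H\le1\}.$$
We assume that $P$ is bounded, and that there is a finite group $G\subset O(d)$ such that
\begin{itemize}
\item[(i)] $G$ permutes $\nu_1,\dots,\nu_J$ transitively;
\item[(ii)] the stabilizer $G_1$ of $\nu_1$ fixes only the multiples of $\nu_1$.
\end{itemize}
Every regular polytope of inradius one qualifies, with its full symmetry group. So do the rhombic dodecahedron and the rhombic triacontahedron. Our first result answers part (i).

\begin{theo}\label{t1}
There is $m_0>1$ such that, for every $m\in(1,m_0)$, equation \eqref{pme} has a solution \eqref{ss} with exponent $\alpha_m$ and a continuous $G$-invariant profile $V_m\ge0$ satisfying
$$(1-C\e)P\subset\{V_m=0\}\subset(1+C\e)P .$$
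As $m\to1$, we have $\alpha_m\to1$ and $V_m\to(H-1)_+$ locally uniformly. The solution extends continuously past $t=0$, and $v(\cdot,0)$ is positive away from the origin and homogeneous of degree $2-1/\alpha_m$.
\end{theo}

For the eikonal equation, the Hopf--Lax formula shows that focusing at the origin is governed by the maximum points of $v_0/|x|^2$. The same points appear in our answer to part (ii).

\begin{theo}\label{t2}
Let $v_0$ be continuous and $G$-invariant, vanish near the origin, and satisfy $0\le v_0\le C|x|$. Suppose that $v_0/|x|^2$ attains its maximum exactly at the points $r_0\nu_j$ for some $r_0>0$, and is $C^2$ near them with negative definite Hessian. Then for all $m$ sufficiently close to $1$, depending on $v_0$, there are $t_*,c_*>0$ such that the solution of \eqref{pme} with initial value $v_0$ satisfies
$$\lim_{t\uparrow t_*}(t_*-t)^{1-2\alpha_m}\,v\big((t_*-t)^{\alpha_m}y,t\big)=c_*^2V_m(y/c_*)$$
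locally uniformly in $y$. For $t<t_*$ near $t_*$, the component of $\{v(\cdot,t)=0\}$ containing the origin lies between the two polytopes $(1\pm C\e)c_*(t_*-t)^{\alpha_m}P$.
\end{theo}

The data \eqref{data} satisfy these hypotheses for every $k\ge3$ and $0<\eta<1$, with $P$ a regular $k$-gon. The last theorem answers part (iii).

\begin{theo}\label{t3}
Let $2\beta$ be the smallest angle between two of the normals, and let $N$ be the number of $\nu_j$ making this angle with $\nu_1$. Then, as $m\to1$,
\begin{equation}\label{EK}
1-\alpha_m=(1+o(1))\,\frac{4N\sin^3\beta}{\sqrt{2\pi(m-1)}}\,\exp\Big(-\frac{2\beta\tan\beta}{m-1}\Big).
\end{equation}
\end{theo}

In particular $\alpha_m<1$, so the pressure is not Lipschitz at the focus. For the $k$-gon, $\beta=\pi/k$ and $N=2$. At $(k,m)=(3,1.4)$, $(4,1.2)$, $(5,1.1)$, the leading term in \eqref{EK} equals $0.0004$, $0.0010$, $0.0002$. The values of $1-\alpha$ computed in \cite[Table III]{BAA} are $0.0004$, $0.0015$, $0.0003$.

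Our results concern $m$ near $1$. We do not treat the whole interval $(1,m_k)$, nor do we prove that $V_m$ lies on one of the bifurcating branches. Stability is proved only among symmetric solutions; without symmetry, holes are observed to elongate \cite{BAA}.

We obtain $V_m$ from the fixed point of a renormalization map, a version of the numerical scheme in \cite{BAA}. In similarity variables, the characteristics of the eikonal solution $(H-1)_+$ issue from the points $2\nu_j$, where the pressure is positive. Near these points the linearized operator is of Ornstein--Uhlenbeck type, as in the blow-up analysis of \cite{BK}. Assumption (ii) leaves only two non-decaying modes, and rescaling removes both. Elsewhere we use barriers and a weighted $L^1$ estimate, so no regularity of the free boundary is needed. The weight plays the role of the Lyapunov function in Harris' ergodic theorem \cite{HM}. Formula \eqref{EK} is an Eyring--Kramers law for an irreversible diffusion (compare \cite{FW,BR}), and we prove it by testing the equation against an explicit adjoint solution.

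Section 2 contains notation and preliminary estimates. In Section 3 we construct a family of profiles invariant under renormalization. In Section 4 we show that renormalization is a contraction and deduce Theorem \ref{t1}. Theorem \ref{t2} is proved in Section 5, and Theorem \ref{t3} in Sections 6--7.

\section{Symmetric polytopes and preliminary estimates}

\subsection{Notations}
We take $\nu_1$ as the first coordinate vector and write
$$\Sigma=\{y:H(y)=y_1\},\quad z=y_1-1,\quad \varrho=\min_j|y-2\nu_j|,\quad X=\frac{y-2\nu_1}{\sqrt\e},$$
and $\X=(1+|X|^2)^{1/2}$. A $G$-invariant function is determined by its values on the cone $\Sigma$, where $\varrho=\sqrt\e|X|$. Note that
\begin{equation}\label{par}
H-1=\tfrac14|y|^2-\tfrac14\varrho^2 .
\end{equation}
The letters $c,C$ denote positive constants independent of $\e$, and $\e$ is always small.

A solution of \eqref{pme} means a continuous $v\ge0$ such that $u=v^{1/\e}$ solves $u_t=\frac\e m\Delta u^m$ in distributions. We use the following standard facts \cite{AB,BCP,DK,V}.
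\begin{itemize}
\item[(a)] Continuous data $0\le v_0=o(|x|^2)$ generate a solution for all $t>0$, which is unique on every time strip. It is the increasing limit of solutions with compactly supported data, and the comparison principle holds on bounded cylinders.
\item[(b)] One has $\Delta v\ge-d/(2t)$, and the set $\{v(\cdot,t)>0\}$ does not shrink.
\item[(c)] For fixed $m$, locally bounded families of solutions are locally equicontinuous for $t>0$.
\item[(d)] Two solutions satisfy Kato's inequality $|u-\tilde u|_t\le\frac\e m\Delta|u^m-\tilde u^m|$.
\end{itemize}
Where $v>0$, we also use the local H\"older, gradient and Schauder estimates for scalar uniformly elliptic or parabolic equations with quadratic growth in the gradient \cite{LU,LSU}.

If $v$ is a solution, so is $\kappa v(x/r,\kappa t/r^2)$ for $\kappa,r>0$. For the solution with initial value $V$ we put $V^\tau(y)=e^\tau v(e^{-\tau}y,1-e^{-\tau})$. Then
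\begin{equation}\label{flow}
\partial_\tau V^\tau=F(V^\tau),\qquad F(\psi):=\e\psi\Delta\psi+|\D\psi|^2-y\cdot\D\psi+\psi .
\end{equation}

\subsection{Rounding the polytope}
Let $q=1+\frac1{2\e}$ and
$$H_q(y)=\Big(\sum_j(\nu_j\cdot y)_+^q\Big)^{1/q},\qquad t_j=\frac{(\nu_j\cdot y)_+}{H_q},\qquad\vartheta=\sum_{j\ge2}t_j^{q-1}.$$
In a fixed neighborhood of $2\nu_1$ we have $\vartheta\le Ce^{-c/\e}$.

\begin{lemm}\label{l21}
In $\Sigma\setminus\{0\}$,
\begin{gather*}
0\le H_q-H\le C\e\vartheta|y|,\qquad|\D H_q-\nu_1|\le2\vartheta,\\
0\le\e|y|\Delta H_q\le C(\vartheta+e^{-c/\e}),\qquad F(H_q-1)\le-c\vartheta+Ce^{-c/\e}.
\end{gather*}
\end{lemm}

\begin{proof}
The function $H_q$ is convex and one-homogeneous, and
$$\sum t_j^q=1,\qquad\D H_q=\sum t_j^{q-1}\nu_j,\qquad\e H_q\Delta H_q=\tfrac12\Big(\sum t_j^{q-2}-|\D H_q|^2\Big).$$
In $\Sigma$ we have $t_1^q\ge1/J$ and $qt_1^{q-1}(1-t_1)\le1-t_1^q\le\vartheta$. This gives the first two estimates. For $0<\eta<\frac12$, separating the indices $j\ge2$ with $t_j\ge1-\eta$ from the others, we get
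$$\sum t_j^{q-2}-1=\sum t_j^{q-2}(1-t_j^2)\le(C\e+4\eta)\vartheta+J(1-\eta)^{q-2}.$$
The third estimate follows. Since $\nu_1\cdot\nu_j\le1-c$ for $j\ge2$, the Cauchy--Schwarz inequality gives
$$|\D H_q|^2\le\Big(\sum t_j^{q-1}\Big)^2-c\vartheta\le\sum t_j^{q-2}-c\vartheta .$$
Hence $F(H_q-1)\le\e H_q\Delta H_q+|\D H_q|^2-1\le\sum t_j^{q-2}-1-c\vartheta/2$, and it remains to fix $\eta$ small.
\end{proof}

\subsection{The Ornstein--Uhlenbeck operator}
In the variable $X$, let
$$L_0=\Delta-X\cdot\D+1,\qquad\gamma_\pm=e^{-|X|^2/4\pm X_1},\qquad\|g\|_0=\int_{\R^d}|g|(\gamma_++\gamma_-)\,dX .$$

\begin{lemm}\label{l22}
Let $T\ge2$, and let $g$ be a $G_1$-invariant solution of $g_\tau=L_0g$ on $\R^d\times(0,T]$. Suppose that $\|g(\tau)\|_0$ is bounded and $\limsup_{\tau\to0}\|g(\tau)\|_0\le1$. Then there is $l=l_0+l_1X_1$ with $|l_0|\le Ce^T$, $|l_1|\le C$ and
$$|g(X,T)-l|\le Ce^{-T}|X|^2\exp(Ce^{-2T}|X|^2),$$
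where $C$ depends only on $d$.
\end{lemm}

\begin{proof}
Let $p_t(X,\cdot)$ be the Gaussian density with mean $e^{-t}X$ and covariance $(1-e^{-2t})I$. It decays faster than $e^{-|Y|^2/3}$. Testing the equation against cutoffs of this kernel therefore gives Mehler's formula
$$g(X,T)=e^{t}\int p_t(X,Y)g(Y,T-t)\,dY,\qquad0<t<T.$$
For $t\ge1$ and $k\le2$ we have $|D_X^kp_t|\le Ce^{-kt}\exp(-|Y|^2/4+Ce^{-2t}|X|^2)$. Letting $t\to T$, we obtain $|D^kg(X,T)|\le Ce^{(1-k)T}\exp(Ce^{-2T}|X|^2)$. Take for $l$ the first order Taylor polynomial of $g(\cdot,T)$ at $0$. By assumption (ii), it depends only on $X_1$.
\end{proof}

\begin{lemm}\label{l23}
Suppose that $L_0g+f_0+f_1X_1=0$ on $\R^d$ with constants $f_0,f_1$, that $|g|\le Ce^{7|X|^2/16}$, and that $g(0)=0$, $\D g(0)=0$. Then $g=0$ and $f_0=f_1=0$.
\end{lemm}

\begin{proof}
The operator $L_0$ is symmetric for $e^{-|X|^2/2}dX$, and multiplies Hermite polynomials of degree $k$ by $1-k$. So $g$ is orthogonal to those of degree at least two. Hence, for some affine $l$, all moments of $(g-l)e^{-|X|^2/2}$ vanish. This function has an entire Fourier transform, so $g=l$. The conditions at $0$ give $g=0$, and then $f_0=f_1=0$.
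\end{proof}

\section{An invariant family of profiles}

In this section and the next, $\delta\ge\e^3$ is a second small parameter, and $o(\cdot)$ refers to $\e+\delta\to0$. Let
$$\omega=(\e+\varrho^2)(1+\varrho^2)^{-1/4}.$$
This is an increasing function of $\varrho$, and $\omega\ge\e\X$ in $\Sigma$. For $l=l_0+l_1X_1$, let $\K(\delta;l)$ be the family of continuous $G$-invariant functions $V$ with
$$(H-1+\e l-\delta\omega)_+\le V\le(H_q-1+\e l+\delta\omega)_+\quad\text{in }\Sigma,$$
and let $\K(\delta)=\K(\delta;0)$. Put $\Gamma_V=4V/|y|^2$, and consider on $\Sigma$ the measures
$$d\mu_\pm=(|y|/2)^{\pm2/\sqrt\e-d}\,dX,\qquad\mu=\mu_++\mu_- .$$
Their densities are understood to vanish outside $\Sigma$. Define
$$I_\pm(V)=\int\Gamma_V^{1/\e}d\mu_\pm,\qquad D(V,W)=\int\big|\Gamma_V^{1/\e}-\Gamma_W^{1/\e}\big|\,d\mu .$$
We parametrize the rescalings of a profile by
$$Z_{p,\theta}V=\kappa V(\cdot/r),\qquad r=e^{\sqrt\e\,\theta/2},\quad\kappa=e^{\e p}r^2 .$$
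A change of variables gives
\begin{equation}\label{Z}
I_\pm(Z_{p,\theta}V)=e^{p\pm\theta}I_\pm(V),\qquad D(Z_{p,\theta}V,Z_{p,\theta}W)\le e^{|p|+|\theta|}D(V,W).
\end{equation}
Call $V$ \emph{normalized} if $I_\pm(V)=I_\pm((H-1)_+)$. If $0<I_\pm(V)<\infty$, then $V$ has exactly one normalized rescaling $\Pi V$. For fixed $T$, the renormalization map is
$$RV=\Pi(V^T).$$

\begin{prop}\label{p31}
Fix $T$ sufficiently large. If $\e+\delta$ is small and $\delta\ge\e^2$, then $R$ maps $\K(\delta)$ into $\K(\delta/2)$.
\end{prop}

The proof rests on three lemmas.

\begin{lemm}\label{l31}
If $V\in\K(\delta)$ and $\e+\delta$ is small, then
\begin{equation}\label{Gam}
\Gamma_V\le(1+C\e)(1+c\varrho^2)^{-1/4}.
\end{equation}
For each $k$ and small $\e$, we have $\Gamma_V^{1/\e-1}d\mu/dX\le C_k\X^{-k}$. Moreover, $\Gamma_V^{1/\e}d\mu_\pm/dX\to\gamma_\pm$ locally uniformly and in $L^1(dX)$.
\end{lemm}

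\begin{proof}
We have $V=0$ for $|y|\le\frac12$. Elsewhere, \eqref{par} and Lemma \ref{l21} give
$$\Gamma_V\le1-\frac{\varrho^2}{2|y|^2}+C\e,\qquad\Gamma_V\le\frac C{|y|}+\frac{C\delta}{|y|^{1/2}} .$$
Using the second bound for large $\varrho$ and the first otherwise, we get \eqref{Gam}. For $|y|\ge\frac12$,
$$d\mu/dX\le C\exp\big(C\e^{-1/2}\log(1+\varrho)\big)\le C(1+c\varrho^2)^{1/(16\e)} .$$
So $\Gamma_V^{1/\e-1}d\mu/dX\le C(1+c\e|X|^2)^{-1/(8\e)}\le C_k\X^{-k}$. Finally, $\Gamma_V=1-\e|X|^2/4+o(\e)$ for bounded $X$.
\end{proof}

\begin{lemm}\label{l32}
Let $V\in\K(\delta;l)$ with $|l_0|+|l_1|\le K\delta$. If $\e+\delta$ is small depending on $K$, then $\Pi V=Z_{p,\theta}V$ with $|p|+|\theta|\le C(K+1)\delta$, and $\Pi V\in\K(C\delta)$. The constant $C$ is independent of $K$.
\end{lemm}

\begin{proof}
Let $|p|+|\theta|=O(\delta)$. In $\Sigma$,
\begin{align*}
Z_{p,\theta}(H-1)-(H-1)&=(2\kappa/r-\kappa-1)+(\kappa/r-1)\sqrt\e X_1\\
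&=\e(p+\theta X_1/2)+o(\delta)\omega .
\end{align*}
Also $(\kappa/r-1)(H_q-H)=o(\delta)\omega$, and replacing $y$ by $y/r$ changes $X$ by $O(\delta)\X$. Therefore
\begin{equation}\label{shift}
Z_{p,\theta}\,\K(\delta;l)\subset\K(2\delta;\,l+p+\theta X_1/2).
\end{equation}
After a first rescaling we may thus assume $V\in\K(2\delta)$. By Lemma \ref{l21} and $\delta\ge\e^3$, we then have $|V-(H-1)_+|\le C\delta\e\X^7$. The mean value theorem and Lemma \ref{l31} give $|I_\pm(V)-I_\pm((H-1)_+)|\le C\delta$. By \eqref{Z}, a second rescaling with $|p|+|\theta|\le C\delta$ normalizes $V$. We conclude by \eqref{shift} and $\e\X\le\omega$.
\end{proof}

\begin{lemm}\label{l33}
There is $C_0$ such that the following holds with $B=C_0\e(e^\tau-1)+e^{-\tau/4}\omega$. If $V\in\K(\delta)$ and $\e+\delta$ is small depending on $T$, then
$$(H-1-\delta B)_+\le V^\tau\le(H_q-1+\delta B)_+,\qquad0\le\tau\le T.$$
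In particular, $V^\tau\in\K(C_T\delta)$.
\end{lemm}

\begin{proof}
Write either barrier as $\psi_+$, with $\psi=\psi_0+w$ and $w=\pm\delta B$. We work in the interior of $\Sigma$ at points where $\psi>0$. There $|y|\ge\frac12$, $\psi\le C(1+\omega)$, and
\begin{align*}
F(\psi)-\psi_\tau={}&\big[\e\psi\Delta w+w-(y-2\nu_1)\cdot\D w-w_\tau\big]\\
&+F(\psi_0)+\e w\Delta\psi_0+2(\D\psi_0-\nu_1)\cdot\D w+|\D w|^2 .
\end{align*}
Direct differentiation shows that
$$\omega-(y-2\nu_1)\cdot\D\omega\le2\e-\omega/2,\qquad|\D\omega|^2\le C\omega,\qquad|\Delta\omega|\le C.$$
So for $C_0$ large, the bracket with $B$ in place of $w$ is at most $-e^{-\tau/4}\omega/8$.

For the lower barrier $\psi_0=z$, and the second line equals $|\D w|^2\ge0$. For the upper barrier we use Lemma \ref{l21} and $B\le C_T\omega\le C_T|y|\sqrt\omega$. The second line is then at most
$$-c\vartheta+Ce^{-c/\e}+C_T\delta\sqrt\omega\,(\vartheta+e^{-c/\e})+C\delta^2\omega\le C_T\delta^2\omega+Ce^{-c/\e}=o(\delta)\omega .$$
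Thus both differential inequalities hold almost everywhere in $\{\psi>0\}$.

On $\R^d\setminus\{0\}$, the upper $\psi$ is a minimum of $J$ functions of class $C^2$, and the lower $\psi$ is a maximum of such functions. So $\psi_+^{1+1/\e}$ is locally semiconcave in the first case and locally semiconvex in the second. The singular part of its Laplacian therefore has the required sign, and the inequalities hold weakly. The comparison principle finishes the proof.
\end{proof}

Near $X=0$, the function $g=(V^\tau-z)/(\delta\e)$ solves
\begin{equation}\label{core}
g_\tau=(1+\sqrt\e X_1+\delta\e g)\Delta_Xg-X\cdot\D_Xg+g+\delta|\D_Xg|^2 .
\end{equation}
By Lemma \ref{l33} it is locally bounded in $X$. Hence it is bounded in $C^k_{loc}(\R^d\times(0,T])$ for every $k$, uniformly as $\e+\delta\to0$.

\begin{proof}[Proof of Proposition \ref{p31}]
Suppose the assertion fails along a sequence with $\e+\delta\to0$. A subsequence of the functions $g$ converges to a solution $\bar g$ of $\bar g_\tau=L_0\bar g$ with $|\bar g|\le C_0(e^\tau-1)+\X^2$. Let $l$ be the affine function that Lemma \ref{l22} associates with $\bar g$. Far out in the sequence,
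$$|V^T-z-\delta\e l|\le Ce^{-T}\delta\omega\qquad\text{for }|X|\le e^T .$$
For $|X|\ge e^T$ we have $\omega\ge\frac12\e e^T|X|$, and so $B+\e|l|\le Ce^{-T/4}\omega$ at $\tau=T$. Together with Lemma \ref{l33}, this gives $V^T\in\K(Ce^{-T/4}\delta;\delta l)$. By Lemma \ref{l32}, $RV\in\K(Ce^{-T/4}\delta)$ with $C$ independent of $T$. For $T$ large this is a contradiction.
\end{proof}

\section{Contraction and proof of Theorem \ref{t1}}

\begin{prop}\label{p41}
Fix $T$ sufficiently large. If $\e+\delta$ is small, then $D(RV,RW)\le\frac12D(V,W)$ for all normalized $V,W\in\K(\delta)$.
\end{prop}

We first show that the distance between two solutions concentrates near the points $2\nu_j$.

\begin{lemm}\label{l41}
Fix $T\ge2$ and a large $K$. If $V,W\in\K(\delta)$ and $\e+\delta$ is small, then $D(V^\tau,W^\tau)\le e^{C\tau}D(V,W)$ for $\tau\le T$, and
$$\int_{|X|\ge2K}\big|\Gamma_{V^T}^{1/\e}-\Gamma_{W^T}^{1/\e}\big|\,d\mu\le C_TK^{-2}D(V,W).$$
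\end{lemm}

\begin{proof}
By Kato's inequality, $h=|(V^\tau)^{1/\e}-(W^\tau)^{1/\e}|$ satisfies
$$h_\tau\le\e\Delta(Ah)-y\cdot\D h+h/\e,$$
where $A$ lies between $V^\tau$ and $W^\tau$. Let $\phi_\pm=(|y|/2)^{-k_\pm-d}$ with $k_\pm=2/\e\mp2/\sqrt\e$. By symmetry, $D(V^\tau,W^\tau)$ is a constant multiple of $\int_{\R^d}h(\phi_++\phi_-)\,dy$. These test functions are admissible, because $h$ vanishes near $0$ and grows at most like $|y|^{3/(2\e)}$. Where $h>0$, \eqref{Gam} gives
\begin{align*}
\frac{\e A\Delta\phi_\pm+\operatorname{div}(y\phi_\pm)+\phi_\pm/\e}{\phi_\pm}
&=\frac\e4\Gamma_A(k_\pm+d)(k_\pm+2)-k_\pm+\frac1\e\\
&=-(1-\Gamma_A)\frac{1\mp2\sqrt\e}\e+O(1)\le C-\frac c\e\min(\varrho^2,1).
\end{align*}
This proves the first assertion.

Next let $\chi$ be a smooth increasing function of $\varrho/(K\sqrt\e)$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Testing with $\chi\phi_\pm$ produces the additional terms
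$$\big[\e A\Delta\chi+(2\e A\D\log\phi_\pm+y)\cdot\D\chi\big]\phi_\pm .$$
On the support of $\D\chi$ we have $\Gamma_A=1+O(\e K^2)$, so $2\e A\D\log\phi_\pm+y=O(\sqrt\e)$ and the bracket is bounded. Hence $Y(\tau)=\int\chi\,|\Gamma_{V^\tau}^{1/\e}-\Gamma_{W^\tau}^{1/\e}|\,d\mu$ satisfies
$$Y'\le(C-cK^2)Y+Ce^{C\tau}D(V,W).$$
Integration gives the second assertion.
\end{proof}

\begin{lemm}\label{l42}
Let $W\in\K(\delta)$ and $U=W^T$, where $T\ge2$ is fixed. As $\e+\delta+|p|+|\theta|\to0$,
$$\big(\Gamma_{Z_{p,\theta}U}^{1/\e}-\Gamma_U^{1/\e}\big)\frac{d\mu_\pm}{dX}=(p+\theta X_1/2)\gamma_\pm+o(|p|+|\theta|)\quad\text{in }L^1(dX).$$
\end{lemm}

\begin{proof}
We have $\Gamma_{Z_{p,\theta}U}^{1/\e}(y)=e^p\,\Gamma_U^{1/\e}(e^{-\sqrt\e\theta/2}y)$. In the variable $X$, these dilations are affine maps tending to the identity. By Lemma \ref{l31} and integration in $\theta$, it suffices to show that
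\begin{equation}\label{der}
-\frac{\sqrt\e}2\,y\cdot\D\big(\Gamma_U^{1/\e}\big)\frac{d\mu_\pm}{dX}\to\frac{X_1}2\gamma_\pm\quad\text{in }L^1(dX).
\end{equation}
With $\tilde g=(U-z)/\e$, the left side equals
$$\frac2{|y|^2}\big(X_1+2\sqrt\e\,\tilde g-y\cdot\D_X\tilde g\big)\,\Gamma_U^{1/\e-1}\frac{d\mu_\pm}{dX}.$$
By the estimates for \eqref{core}, $\tilde g\to0$ in $C^1_{loc}$, so \eqref{der} holds locally uniformly. On all of $\R^d$ we have $|\tilde g|\le C\X^2$ by Lemma \ref{l33}, and $\Delta_X\tilde g\ge-C$ by (b). The interior $W^{1,1}$ estimate for subharmonic functions gives $\int_{B_1(X)}|\D_X\tilde g|\le C\X^2$. Lemma \ref{l31} now shows that the tails in \eqref{der} are uniformly small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p41}]
Suppose the inequality fails along a sequence with $\e+\delta\to0$. Then $D:=D(V,W)$ is positive, and it tends to $0$ by Lemma \ref{l31}. Let $g=(V^\tau-W^\tau)/(\e D)$. Subtracting the equations \eqref{core} for the two solutions, we see that $g$ solves a linear equation whose coefficients converge in $C^\infty_{loc}(\R^d\times(0,T])$ to those of $\partial_\tau-L_0$. Locally uniformly in $X$,
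\begin{equation}\label{lin}
D^{-1}\big(\Gamma_{V^\tau}^{1/\e}-\Gamma_{W^\tau}^{1/\e}\big)\frac{d\mu_\pm}{dX}=(1+o(1))\,g\gamma_\pm .
\end{equation}
By Lemma \ref{l41} and interior estimates, a subsequence of $g$ converges to a solution of $\bar g_\tau=L_0\bar g$ with $\|\bar g(\tau)\|_0\le e^{C\tau}$. By the tail estimate in that lemma, at $\tau=T$ the left side of \eqref{lin} converges to $\bar g(T)\gamma_\pm$ in $L^1(dX)$.

Choose $p,\theta$ so that $I_\pm(Z_{p,\theta}W^T)=I_\pm(V^T)$. By \eqref{Z} they are $O(D)$, so we may assume that $(p+\theta X_1/2)/D$ converges to an affine function $\bar l$. Lemma \ref{l42} gives
$$\int(\bar g(T)-\bar l)\gamma_\pm\,dX=0,\qquad D^{-1}D(V^T,Z_{p,\theta}W^T)\to\|\bar g(T)-\bar l\|_0 .$$
For large $T$, the function $l$ of Lemma \ref{l22} satisfies $\|\bar g(T)-l\|_0\le Ce^{-T}$. Integration against $\gamma_+$ and $\gamma_-$ gives two independent functionals on the span of $1$ and $X_1$. Hence also $\|l-\bar l\|_0\le Ce^{-T}$.

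Finally, $V^T$ and $Z_{p,\theta}W^T$ are normalized by the same rescaling, whose parameters tend to $0$. So $\limsup D(RV,RW)/D\le Ce^{-T}$, a contradiction for $T$ large.
\end{proof}

From now on we fix $T$ and $\delta_0$ so that Propositions \ref{p31} and \ref{p41} hold for $\e^2\le\delta\le\delta_0$ and all small $\e$. We write $s_1=1-e^{-T}$.

\begin{proof}[Proof of Theorem \ref{t1}]
\emph{Step 1. A fixed point.} Let $V\in\K(\delta_0)$. The sequence $R^nV$ eventually lies in $\K(\e^2)$, is Cauchy for $D$, and is locally equicontinuous by (c). It therefore converges, locally uniformly and geometrically in $D$, to a normalized $V_*\in\K(\e^2)$ with $RV_*=V_*$. The limit does not depend on $V$.

By Lemma \ref{l32}, $V_*=Z_{p,\theta}V_*^T$ with $|p|+|\theta|=O(\e^2)$. So the estimates for \eqref{core} show that
\begin{equation}\label{small}
(V_*-z)/\e^3\ \text{ is bounded in }C^2_{loc}\text{ as a function of }X,\text{ uniformly in }\e.
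\end{equation}

\emph{Step 2. Self-similarity.} Let $v_*$ be the solution with initial value $V_*$. Write $v_*(\cdot,s)=\kappa(s)W_s(\cdot/r(s))$ with $W_s$ normalized, and put $\lambda(s)=r(s)^2/\kappa(s)$. The weak formulation shows that $I_\pm(v_*(\cdot,s))$, and hence $\kappa$ and $r$, are $C^1$ on $[0,s_1]$. By Lemmas \ref{l32} and \ref{l33}, the curve $\mathcal C=\{W_s:0\le s\le s_1\}$ lies in $\K(C\e^2)\subset\K(\delta_0)$. Scaling and $W_{s_1}=W_0$ give
$$RW_s=W_{s+s_1\lambda(s)},\qquad W_{s_1+\lambda(s_1)s}=W_s,\qquad0\le s\le s_1 .$$
The continuous function $s+s_1\lambda(s)$ takes every value in $[s_1,s_1+\lambda(s_1)s_1]$. Hence $\mathcal C\subset R(\mathcal C)$. Since $R$ at least halves diameters, $\mathcal C=\{V_*\}$.

Thus $v_*(\cdot,s)=\kappa(s)V_*(\cdot/r(s))$. Differentiating the weak formulation at $s=0$, we find that $V_*$ is a weak solution of
\begin{equation}\label{prof}
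\e V\Delta V+|\D V|^2-a\,y\cdot\D V+bV=0,
\end{equation}
with $a=-r'(0)$ and $b=-\kappa'(0)$. Inserting \eqref{small}, we obtain for $|X|\le1$
$$(1-2a+b)+(b-a)\sqrt\e X_1=O\big(\e^3+\e^{5/2}(|a-1|+|b-1|)\big).$$
It follows that $|a-1|+|b-1|\le C\e^{5/2}$. Put
\begin{equation}\label{alpha}
\alpha_m=\frac a{2a-b},\qquad V_m=\frac{V_*}{2a-b}.
\end{equation}
Then $V_m$ solves \eqref{prof} with $(\alpha_m,2\alpha_m-1)$ in place of $(a,b)$. This says that \eqref{ss} solves \eqref{pme}.

\emph{Step 3. The hole.} Since $V_*\in\K(\e^2)$, we have $V_m\to(H-1)_+$ locally uniformly, $V_m=0$ on $(1-C\e)P$, and $V_m>0$ where $1+C\e\le H\le3$. By (a), the solution extends continuously to all times. By (b), positivity persists, so $V_m>0$ wherever $H\ge1+C\e$, and $v(x,0)>0$ for $x\ne0$. The homogeneity of $v(\cdot,0)$ follows from \eqref{ss}.
\end{proof}

\section{Limiting shape of closing holes and proof of Theorem \ref{t2}}

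We first show that the solution enters the invariant family. In this section constants may depend on $v_0$.

\begin{lemm}\label{l51}
Let $v_0$ be as in Theorem \ref{t2}. For small $\e$, some time slice of the solution has a rescaling in $\K(\delta_0)$.
\end{lemm}

\begin{proof}
After a rescaling, $V=v_0$ satisfies $\max\Gamma_V=1$, with the maximum attained at the points $2\nu_j$. By \eqref{par}, near $2\nu_1$ we have
$$V=z+\tfrac14(y-2\nu_1)\cdot B_0(y-2\nu_1)+o(\varrho^2)$$
with a symmetric matrix $B_0<I$. The hypotheses also give $K>0$ and $\lambda_0\in(0,1)$ with
$$V\ge(z-K|y-2\nu_1|^2)_+,\qquad V\le\big(\tfrac14|y|^2-\tfrac14(1-\lambda_0)\varrho^2\big)_+ .$$
Let $\delta=\delta_0/4$. We choose in turn $\tau_1$ large, $\eta$ small, $C_1$ large and $\e$ small, and work on $[0,\tau_1]$. Put $A(\tau)=C_1(e^\tau-1)$.

\emph{Step 1. Barriers.} The function $\psi=z-Ke^{-\tau}|y-2\nu_1|^2-\e A$ is bounded above independently of $C_1$, and $F(\psi)-\psi_\tau\ge\e(C_1-2dK\psi)$ where $\psi>0$. So $\psi_+$ is a lower barrier.

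For the upper barrier let $\hat H(y)=\int H(y+\eta|y|\xi)\chi(\xi)\,d\xi$, where $\chi$ is a radial mollifier supported in the unit ball. This function is one-homogeneous, smooth away from $0$, and equal to $H$ near the points $2\nu_j$. Also $H\le\hat H\le H+\eta|y|$ and $|\D\hat H|\le1+\eta$. Hence $Y=|y|^2/4-\hat H+1$ satisfies
$$\varrho^2/8\le Y\le\varrho^2/4,\qquad|\D Y|^2-Y=|\D\hat H|^2-1\le C\eta\varrho^2 .$$
Let $\lambda'=-\lambda(1-\lambda)/2$ with $\lambda(0)=\lambda_0$, so that $\lambda\le Ce^{-\tau/2}$. Let
$$\psi=\tfrac14|y|^2-(1-\lambda)Y+\e A=\hat H-1+\lambda Y+\e A .$$
This function is negative near $0$. Where it is positive,
$$F(\psi)-\psi_\tau\le C_\eta\e(1+\varrho^2)-\tfrac12\lambda(1-\lambda)Y+C\eta\varrho^2-C_1\e\le0 .$$
So $V^\tau\le\psi_+$. In addition, $v\le L(\sqrt{1+|x|^2}+2Lt)$ for $t\le1$ by comparison, if $v_0\le L|x|$ and $\e$ is small. This gives $V^\tau\le C(|y|+e^\tau)$.

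At $\tau=\tau_1$ we use the first upper bound for $\varrho\le e^{3\tau_1/4}$, where $\lambda Y\le Ce^{-\tau_1/8}\omega$, and the second for larger $\varrho$. For the lower bound, note that $\{z>\delta\omega\}$ is bounded. We obtain
\begin{equation}\label{rough}
(H-1-\delta\omega-C_2\e)_+\le V^{\tau_1}\le(H-1+2\delta\omega+C_2\e)_+,\qquad C_2=A(\tau_1).
\end{equation}

\emph{Step 2. The region of bounded $X$.} By Step 1, $g=(V^\tau-z)/\e$ satisfies $-K|X|^2-C_2\le g\le\lambda_0|X|^2/4+C_2$ for bounded $X$. It solves \eqref{core} with $1$ in place of $\delta$. As $\e\to0$, subsequences converge locally uniformly on $\R^d\times[0,\tau_1]$ to solutions of
$$\bar g_\tau=L_0\bar g+|\D\bar g|^2,\qquad\bar g(X,0)=\tfrac14X\cdot B_0X .$$
The function $h=\exp(\bar g-|X|^2/4)$ is bounded, tends to $0$ at infinity, and solves $h_\tau=\Delta h+h\log h+\frac d2h$. The derivative of $h\log h$ is bounded above on bounded intervals, so the maximum principle shows that the limit is unique. It is therefore the explicit solution
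$$\bar g=b_0(\tau)+\tfrac14X\cdot B(\tau)X,\qquad B'=B^2-B,\quad b_0'=b_0+\tfrac12\operatorname{tr}B,$$
with $B(0)=B_0$ and $b_0(0)=0$. Since $B_0<I$, we have $\|B(\tau_1)\|\le\delta$ for $\tau_1$ large.

Put $l_0=b_0(\tau_1)$. Outside a fixed ball in the variable $X$ we have $(C_2+|l_0|)\e\le\delta\omega$ in $\Sigma$, and we use \eqref{rough}. Inside it we use the convergence of $g$. This gives $V^{\tau_1}\in\K(3\delta;l_0)$. Since $\e|H_q-2|\le C\sqrt\e\,\omega$, we conclude that $e^{-\e l_0}V^{\tau_1}\in\K(4\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Write $\alpha=\alpha_m$. By Lemma \ref{l51}, there are times $t_n$ and profiles $W_n\in\K(\delta_0)$ with
$$v(\cdot,t_n)=\kappa_nW_n(\cdot/r_n),\quad W_{n+1}=RW_n,\quad t_{n+1}-t_n=s_1\lambda_n,\quad\lambda_n=r_n^2/\kappa_n .$$
We know that $D(W_n,V_*)\to0$ geometrically. The solution with initial value $V_*$ is
$$v_*(x,s)=(1-s/s_*)^{2\alpha-1}V_*\big(x/(1-s/s_*)^\alpha\big),\qquad s_*=(2a-b)^{-1}.$$
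Let $\lambda_*=1-s_1/s_*\in(0,1)$. By \eqref{Z}, the ratios $r_{n+1}/r_n$ and $\lambda_{n+1}/\lambda_n$ are smooth functions of $I_\pm(W_n^T)$. By Lemma \ref{l41}, they converge geometrically to their values for $V_*$, which are $\lambda_*^\alpha$ and $\lambda_*$. Consequently $t_n$ increases to a finite $t_*$, and
$$(t_*-t_n)/\lambda_n\to s_*,\qquad r_n/\lambda_n^\alpha\to c_1>0 .$$
By Lemma \ref{l41} and (c), $\kappa_n^{-1}v(r_nx,t_n+\lambda_ns)\to v_*(x,s)$ locally uniformly on $\R^d\times[0,s_1]$. Since $\kappa_n\lambda_n^{1-2\alpha}\to c_1^2$ and $V_*=V_m/s_*$, this is the asserted limit with $c_*=c_1s_*^{-\alpha}$.

For large $n$ we have $W_n^\tau\in\K(C\e^2)$ on $[0,T]$. So at time $t_n+\lambda_ns$ the hole lies between $(1\pm C\e)r_n(1-s)P$. As $\alpha$ and $s_*$ are $1+O(\e^2)$, the last assertion follows.
\end{proof}

\section{The adjoint linearized equation}

The linearization of $F$ at the plane wave $z$ is
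$$L=\e z\Delta-(y-2\nu_1)\cdot\D+1 .$$
Here we construct the solution of $L^*\varphi=0$ that is dual to the neutral mode $z-1$.

For $\zeta=(\xi,\eta)\in\mathbb C\times\mathbb C^{d-1}$ write $r^2=\eta\cdot\eta$, and define
$$E=\cos r-\xi\frac{\sin r}r,\qquad A=\frac{\xi\cos r+r\sin r}E,\qquad\Lambda=-\log E .$$
The expression $E^{-1/\e}$ is the classical joint Laplace transform of a squared Bessel process and its time integral \cite{PY}, but we verify directly everything we need. With $\mathcal D=(\zeta\cdot\zeta)\partial_\xi-\zeta\cdot\D_\zeta$, differentiation gives
\begin{equation}\label{ric}
\mathcal DE=\xi E,\qquad\mathcal DA=-A .
\end{equation}
Let $\mathcal O=\{\zeta\in\R^d:|\eta|<\pi,\ \xi<|\eta|\cot|\eta|\}$, a convex open neighborhood of $0$.

\begin{lemm}\label{l61}
For $\zeta$ in a compact subset of $\mathcal O$ and $\upsilon=(\upsilon_1,\upsilon')\in\R^d$,
$$|E(\zeta+i\upsilon)|^2\ge E(\zeta)^2(1+c|\upsilon|^2),\qquad|A(\zeta+i\upsilon)|\le C(1+|\upsilon|)^3 .$$
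\end{lemm}

\begin{proof}
At $\zeta+i\upsilon$ we have $r^2=|\eta|^2-|\upsilon'|^2+2i\eta\cdot\upsilon'$. The expansions
$$\frac{\sin r}r=\prod_{k\ge1}\Big(1-\frac{r^2}{k^2\pi^2}\Big),\qquad r\cot r=1+\sum_{k\ge1}\Big(2-\frac{2k^2\pi^2}{k^2\pi^2-r^2}\Big)$$
give
\begin{gather*}
\Big|\frac{\sin r}r\Big|\ge\frac{\sin|\eta|}{|\eta|}\Big(1+\frac{|\upsilon'|^2}{\pi^2}\Big),\qquad\operatorname{Re}(r\cot r)\ge|\eta|\cot|\eta|,\\
|\operatorname{Im}(r\cot r)|\le C|\upsilon'|,\qquad|r\cot r|\le C(1+|\upsilon'|^2).
\end{gather*}
Now use $E=\frac{\sin r}r(r\cot r-\xi)$ and $A=(\xi r\cot r+r^2)/(r\cot r-\xi)$.
\end{proof}

Thus $\Lambda$ is holomorphic on $\mathcal O+i\R^d$. Expanding the first inequality at $\upsilon=0$ shows that $D^2\Lambda>0$ on $\mathcal O$. Consider the Legendre transform
$$\Phi(y)=\sup_{\zeta\in\mathcal O}\Phi_\zeta(y),\qquad\Phi_\zeta(y)=\zeta\cdot(y-\nu_1)-\Lambda(\zeta).$$
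With $t=r\cot r-\xi>0$ and $y=(y_1,y')$, we have
$$\Phi_\zeta(y)=zr\cot r+\eta\cdot y'+\log\frac{\sin r}r+\log t-zt .$$
So the supremum is attained when $z>0$, and there $\Phi$ is smooth with $D^2\Phi>0$. Also $\Phi\ge c|y|-C$, $\Phi\ge z-1-\log z$ for $z>0$, and $\Phi=\infty$ for $z\le0$. The sublevel sets of $\Phi$ are therefore compact subsets of $\{z>0\}$. From $\Lambda=\xi+|\zeta|^2/2+O(|\zeta|^3)$ and \eqref{ric} we get
\begin{equation}\label{HJ}
\Phi=\tfrac12|y-2\nu_1|^2+O(|y-2\nu_1|^3)\ \text{ near }2\nu_1,\qquad z|\D\Phi|^2=(y-2\nu_1)\cdot\D\Phi .
\end{equation}

Let $\mathcal J=\{j:\nu_j\ne\pm\nu_1\}$. For $j\in\mathcal J$, let $2\beta_j$ be the angle between $\nu_j$ and $\nu_1$, and put
$$n_j=\nu_j-\nu_1,\qquad\ell_j(y)=n_j\cdot y,\qquad S_j=2\beta_j\tan\beta_j,\qquad z_j=\frac{\sin2\beta_j}{2\beta_j}.$$

\begin{lemm}\label{l62}
For $j\in\mathcal J$ there is a point $y^j$ with
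$$\ell_j(y^j)=0,\quad z(y^j)=z_j,\quad\D\Phi(y^j)=n_j/z_j,\quad\Phi(y^j)=A(n_j/z_j)=S_j .$$
The form $D^2\Phi(y^j)$ and its restriction to $n_j^\perp$ have the same determinant. On compact subsets of $\{z>0\}$,
\begin{equation}\label{conv}
\Phi\ge S_j+\ell_j/z_j+c|y-y^j|^2 .
\end{equation}
\end{lemm}

\begin{proof}
The vector $\zeta=n_j/z_j$ has $\xi=-S_j$ and $|\eta|=2\beta_j$. Hence
$$E(t\zeta)=\frac{\cos(2\beta_jt-\beta_j)}{\cos\beta_j}.$$
In particular $E(\zeta)=1$, $\zeta\in\mathcal O$, $A(\zeta)=S_j$ and $\partial_\xi\Lambda(\zeta)=z_j$. Put $y^j=\nu_1+\D\Lambda(\zeta)$. By \eqref{HJ}, $\ell_j(y^j)=|n_j|^2+2\nu_1\cdot n_j=0$. Then $\Phi(y^j)=-\zeta\cdot\nu_1=S_j$.

Differentiating $\Lambda(t\zeta)$ twice at $t=1$ gives $\zeta\cdot D^2\Lambda(\zeta)\zeta=4\beta_j^2/\cos^2\beta_j=|\zeta|^2$. Since $D^2\Lambda(\zeta)$ is the inverse of $D^2\Phi(y^j)$, Cramer's rule gives the statement on determinants. Finally, \eqref{conv} follows from $D^2\Phi>0$.
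\end{proof}

\begin{lemm}\label{l63}
For small $\e$ there is $\varphi\in C^2(\R^d)$ with $L^*\varphi=0$, $\int\varphi=0$ and $\int z\varphi=1$. For every $\zeta\in\mathcal O$,
\begin{equation}\label{phib}
|\varphi|+\e|\D\varphi|\le C_\zeta\,\e^{-1-d/2}e^{-\Phi_\zeta/\e}\quad\text{on }\R^d,
\end{equation}
where $C_\zeta$ is locally bounded. Locally uniformly in $\{z>0\}$, as $\e\to0$,
\begin{equation}\label{phia}
\varphi=\e^{-1}(2\pi\e)^{-d/2}e^{-\Phi/\e}\big(A(\D\Phi)\sqrt{\det D^2\Phi}+o(1)\big).
\end{equation}
\end{lemm}

\begin{proof}
Define
$$\varphi(y)=\e^{-1}(2\pi\e)^{-d}\int_{\R^d}A(\zeta+i\upsilon)\,e^{-\Phi_{\zeta+i\upsilon}(y)/\e}\,d\upsilon .$$
By Lemma \ref{l61}, the integrand is bounded by $Ce^{-\Phi_\zeta/\e}(1+|\upsilon|)^3(1+c|\upsilon|^2)^{-1/(2\e)}$. So $\varphi$ is $C^2$, is independent of $\zeta\in\mathcal O$ by Cauchy's theorem, and satisfies \eqref{phib}. Varying $\zeta$ near $0$ shows that $\varphi$ and its first two derivatives decay exponentially. Fourier inversion gives, for small $\operatorname{Re}\zeta$,
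$$\int e^{\zeta\cdot(y-\nu_1)/\e}\varphi\,dy=\e^{-1}AE^{-1/\e}.$$
The value and the $\xi$-derivative at $\zeta=0$ give the two moments. The same transform of $L^*\varphi$ equals $(\mathcal D+\xi/\e+1)(\e^{-1}AE^{-1/\e})$, which vanishes by \eqref{ric}. For \eqref{phia}, take the saddle point $\zeta=\D\Phi(y)$, replace $\upsilon$ by $\sqrt\e\,\upsilon$, and apply dominated convergence.
\end{proof}

\section{The proof of Theorem \ref{t3}}

By \eqref{small}, the function $t\mapsto\Gamma_{V_*}(t\nu_1)$ has a critical point at $t=2+O(\e^{5/2})$, with value $1+O(\e^3)$. Using assumption (ii), we can therefore choose $|p|+|\theta|=O(\e^2)$ so that $V=Z_{p,\theta}V_*$ satisfies $V(2\nu_1)=1$ and $\D V(2\nu_1)=\nu_1$.

This profile lies in $\K(C\e^2)$ and still satisfies \eqref{small}. It solves \eqref{prof} with $a,b$ multiplied by $e^{\e p}$. We keep the letters $a,b$, so that $|a-1|+|b-1|\le C\e^{5/2}$ and, by \eqref{alpha},
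\begin{equation}\label{ab}
1-\alpha_m=(1+o(1))(a-b).
\end{equation}
Where $V>0$, the function $w=V-z$ solves
\begin{equation}\label{w}
Lw+f+Q=0,
\end{equation}
with
\begin{align*}
f&=(1-2a+b)+(b-a)(z-1),\\
Q&=|\D w|^2+\e w\Delta w-(a-1)y\cdot\D w+(b-1)w .
\end{align*}
Equivalently,
\begin{equation}\label{Mw}
\mathcal Mw+|\D w|^2+bw+f=0,\qquad\mathcal M=\e V\Delta+(2\nu_1-ay)\cdot\D .
\end{equation}

Let $S=\min_{\mathcal J}S_j=2\beta\tan\beta$, $\Omega_s=\{\Phi\le S+s\}$ and $\Omega=\Omega_1\cap\Sigma$. On $\Omega_1$ we have $V\ge c_0>0$, and on $\Omega$ we have $|w|\le C\e$. For a small fixed $\kappa>0$ put
$$\Psi_j=\big(\tfrac34+\kappa\ell_j\big)\Phi-\tfrac34S,\qquad\Theta=\sum_{j\in\mathcal J}e^{\Psi_j/\e},\qquad\Theta_0=\Theta(2\nu_1)=|\mathcal J|e^{-3S/(4\e)} .$$

\begin{lemm}\label{l71}
We have $|a-1|+|b-1|\le C\Theta_0$. On $\Omega_{1/2}$,
$$|w|+|\D w|+\e|\Delta w|\le C\min(1,\Theta),\qquad|Q|\le C\min(1,\Theta)^2 .$$
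\end{lemm}

\begin{proof}
\emph{Step 1. A barrier.} By \eqref{HJ}, on $\Omega_1$ we have, for small $\kappa$,
$$z|\D\Psi_j|^2-(y-2\nu_1)\cdot\D\Psi_j=-\tfrac3{16}z|\D\Phi|^2+O(\kappa)|y-2\nu_1|^2\le-c\e|X|^2 .$$
Since $V=z+O(\e)$ on $\Omega$, this gives $\mathcal M\Theta\le(C-c|X|^2)\Theta$ there. For small $\kappa$ we also have
\begin{equation}\label{Th}
e^{5\Phi/(8\e)}\le\Theta/\Theta_0\le e^{7\Phi/(8\e)}\ \text{ on }\Omega_1,\qquad\Theta\ge1\ \text{ on }\partial\Omega\cup(\Omega_1\setminus\Omega).
\end{equation}
The last inequality holds because at such points either $\Phi=S+1$, or some $\ell_j\ge0$ and then $\Phi\ge S$ by \eqref{conv}.

Let $W$ be either $-w$ or the Cole--Hopf transform $c_0\e(e^{w/(c_0\e)}-1)$. On $\Omega$, $|W|$ is comparable to $|w|$. By \eqref{Mw} and $V\ge c_0$, we have $\mathcal MW\ge-C_1(W+|f|)$ wherever $W>0$. Fix $\rho\ge1$ so large that $\mathcal M\Theta\le-(C_1+1)\Theta$ for $|X|\ge\rho$, and put
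$$M=\sup_{|X|\le\rho}(|w|+|f|).$$
Since $f$ is affine, $|f|\le CM\X\le CM\Theta/\Theta_0$ on $\Omega_1$. At a positive interior maximum of $W/\Theta$ on $\Omega\cap\{|X|\ge\rho\}$, the two differential inequalities give $W\le C_1|f|$. Taking the boundary values into account, we obtain
\begin{equation}\label{wb}
|w|\le C(\e+M/\Theta_0)\Theta\quad\text{on }\Omega .
\end{equation}

\emph{Step 2. The bound $M\le C\e\Theta_0$.} Suppose that $M/(\e\Theta_0)\to\infty$ along a sequence $\e\to0$. Then $|w|/M\le Ce^{7\Phi/(8\e)}$ by \eqref{Th} and \eqref{wb}. In the variable $X$, \eqref{Mw} reads
$$V\Delta_Xw+\e^{-1/2}(2\nu_1-ay+\D w)\cdot\D_Xw+bw+f=0 .$$
By \eqref{small}, its coefficients converge locally uniformly to those of $L_0$. So a subsequence of $(w/M,f/M)$ converges in $C^1_{loc}$ to a nonzero pair satisfying the hypotheses of Lemma \ref{l23}. This is impossible.

Hence $|w|+|f|\le C\e\Theta$ on $\Omega$, and $|a-1|+|b-1|\le CM/\sqrt\e\le C\Theta_0$.

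\emph{Step 3. Derivatives.} Let $y\in\Omega_{1/2}$. Since $V=H-1+O(\e)$ near $y$, the function $(V(y+\e Y)-V(y))/\e$ is bounded for $|Y|\le2$. Interior estimates for \eqref{prof} at this scale give $|\D V|\le C$.

Thus \eqref{Mw} is a linear equation with bounded drift, and
$$\e|\D w(y)|\le C\sup_{B_\e(y)}(|w|+\e|f|).$$
The function $\log\Theta$ has Lipschitz constant at most $C/\e$. If $B_\e(y)\subset\Omega$, we get $|\D w(y)|\le C\Theta(y)$. Otherwise $\Theta(y)\ge c$ by \eqref{Th}, and the bounds on $w$ and $\D w$ are immediate. The bound on $\e\Delta w$ follows from \eqref{Mw}. The bound on $Q$ follows as well, since $\Theta_0\le\min(1,\Theta)$.
\end{proof}

The next lemma identifies the layer in which two neighboring plane waves collide.

\begin{lemm}\label{l72}
Let $S_j=S$. If $y_\e\to y^j$ and $\ell_j(y_\e)=0$, then in $C^1_{loc}$
$$\e^{-1}w(y_\e+\e Y)\to z_j\log(1+e^s),\qquad s=n_j\cdot Y/z_j .$$
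\end{lemm}

\begin{proof}
Suppose that $\ell_k(y^j)\ge0$ for some $k\in\mathcal J$. Then \eqref{conv} forces $S_k=S$ and $y^k=y^j$, so $n_k=n_j$ and $k=j$. Thus near $y^j$ only $\nu_1$ and $\nu_j$ attain the maximum defining $H$.

By $V\in\K(C\e^2)$, Lemma \ref{l21} and interior estimates, subsequences converge in $C^1_{loc}$ to functions $\bar w$ with
\begin{gather*}
z_j\Delta\bar w+|\D\bar w|^2-(y^j-2\nu_1)\cdot\D\bar w=0,\\
0\le\bar w-z_js_+\le Ce^{-c|s|}.
\end{gather*}
Both $e^{\bar w/z_j}$ and $1+e^s$ are annihilated by $z_j\Delta-(y^j-2\nu_1)\cdot\D$. For the second function this follows from $\ell_j(y^j)=0$ and $|n_j|^2+2\nu_1\cdot n_j=0$.

Their quotient is bounded and tends to $1$ uniformly as $|s|\to\infty$. It solves an elliptic equation without zeroth order term, whose coefficients depend only on $s$. If its supremum or infimum differed from $1$, a limit of translates along $n_j^\perp$ would attain that value, contradicting the strong maximum principle. So the quotient equals $1$.
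\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
\emph{Step 1. An integral formula.} Let $\chi$ be a smooth cutoff, equal to $1$ on $\Omega_{1/4}$ and supported in $\Omega_{1/2}$. We multiply \eqref{w} by $\chi\varphi$ and integrate. Since $L^*(\chi\varphi)$ is supported where $\Phi\ge S+\frac14$, \eqref{phib} gives $\int\chi\varphi Lw=o(e^{-S/\e})$. By Lemma \ref{l63}, $\int\varphi f=b-a$.

Choose finitely many $\zeta$ such that $\max_\zeta\Phi_\zeta\ge S$ on $\partial\Omega_{1/4}$. This maximum is convex and is nonpositive at $2\nu_1$. So outside $\Omega_{1/4}$ it is at least $S\max(1,c|y-2\nu_1|)$. By \eqref{phib} and Lemma \ref{l71},
$$\int(1-\chi)|\varphi f|\le C\Theta_0\,\e^{-1-d/2}e^{-S/\e}=o(e^{-S/\e}).$$
Therefore
\begin{equation}\label{int}
a-b=\int\chi\varphi Q\,dy+o(e^{-S/\e}).
\end{equation}

\emph{Step 2. Localization.} Let $\ell=\max_{\mathcal J}\ell_j$. We claim that on $\Omega_{1/2}$
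$$\min(1,\Theta)^2e^{-(\Phi-S)/\e}\le C\exp\big(-c(|\Phi-S|+|\ell|)/\e\big).$$
If $\ell\ge0$, this follows from $\Phi-S\ge c\ell$. If $\ell\le0$, we have $\Theta\le C\exp([\frac34(\Phi-S)+\kappa\ell\Phi]/\e)$. We then bound $\min(1,\Theta)^2$ by $\Theta$ where $\Phi\ge S$ and by $\Theta^2$ where $\Phi\le S$, noting that $|\Phi-S|\ge c|\ell|$ where $\Phi\le S/2$. This proves the claim.

Combining it with \eqref{conv}, \eqref{phib} and Lemma \ref{l71}, we find that on the set where $\ell=\ell_j$,
\begin{equation}\label{dom}
|\chi\varphi Q|\le C\e^{-1-d/2}e^{-S/\e}\exp\big(-c\,[S_j-S+|y-y^j|^2+|\ell_j|]/\e\big).
\end{equation}
So up to an error $o(e^{-S/\e})$, only small neighborhoods of the $N$ distinct points $y^j$ with $S_j=S$ contribute to \eqref{int}.

\emph{Step 3. Evaluation.} Near such a point write
$$y=y^j+\sqrt\e\,\sigma+\e z_js\,\frac{n_j}{|n_j|^2},\quad\sigma\in n_j^\perp,\ s\in\R,\qquad dy=\e^{\frac{d+1}2}\frac{z_j}{|n_j|}\,d\sigma\,ds .$$
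For fixed $(\sigma,s)$, Lemmas \ref{l62}, \ref{l71} and \ref{l72} give
$$\frac{\Phi-S}\e\to s+\frac12\sigma\cdot D^2\Phi(y^j)\sigma,\qquad Q\to\frac{|n_j|^2e^{2s}}{(1+e^s)^2}.$$
We insert \eqref{phia} and pass to the limit, which \eqref{dom} permits. By Lemma \ref{l62}, $A(\D\Phi(y^j))=S$, and the Gaussian integral in $\sigma$ cancels the determinant. The contribution of $y^j$ is therefore
$$(1+o(1))\frac{Sz_j|n_j|}{\sqrt{2\pi\e}}\,e^{-S/\e}\int_\R\frac{e^s\,ds}{(1+e^s)^2}=(1+o(1))\frac{4\sin^3\beta}{\sqrt{2\pi\e}}\,e^{-S/\e},$$
because $Sz_j=2\sin^2\beta$ and $|n_j|=2\sin\beta$. Summing over the $N$ points and using \eqref{ab}, we obtain \eqref{EK}.
\end{proof}

\end{document}
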